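\documentclass[11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fj}{\mathfrak j}

\title{Transverse dynamics of periodic gravity--capillary\\ water waves of arbitrary amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider two-dimensional periodic gravity--capillary waves on water of finite depth. Their amplitude is not restricted and they may overhang. Let $\alpha$ be the inverse square of the Froude number and $\beta$ the Weber number. For almost every pair $(\alpha,\beta)$ with $\beta\le1/3$ and $\alpha\beta\le1/6$, we prove that along each global curve of waves bifurcating from the uniform flow, all waves outside a discrete set are transversely linearly unstable and give rise to three-dimensional doubly periodic waves. For water, the two inequalities hold as soon as the wave speed exceeds $26$\,cm/s and the depth exceeds $4$\,mm. For general parameters, we prove that a generic wave on such a curve is transversely unstable, under perturbations of the same or twice the same period, exactly when its energy is indefinite. The proofs use a self-adjoint eigenvalue problem for the square of the transverse wavenumber. An explicit test function shows that its lowest eigenvalue is negative at every amplitude, and analytic continuation shows that this eigenvalue is generically simple.
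\end{abstract}

\section{Introduction}

An inviscid fluid of density $\varrho$ lies between the flat bottom $y=0$ and a free surface, which need not be a graph. It is subject to gravity $g$ and surface tension $T$, and the flow is irrotational. In dimensionless variables, and in a frame traveling along the $x$-axis, the velocity potential $\varphi(x,y,z,t)$ satisfies
\begin{equation}\label{euler}
\begin{aligned}
&\Delta\varphi=0\quad\text{in the fluid},\qquad \varphi_y=0\quad\text{on }y=0,\\
&\partial_n\varphi=v_n,\qquad \varphi_t+\tfrac12|\nabla\varphi|^2+\alpha y-\beta\mathcal K=B\quad\text{on the surface}.
\end{aligned}
\end{equation}
Here $v_n$ is the normal velocity of the surface, $\mathcal K$ is twice its mean curvature, $B$ is a constant, and
\[
\alpha=\frac{gh}{c^2},\qquad \beta=\frac{T}{\varrho hc^2}.
\]
We study steady solutions which do not depend on $z$, are symmetric in $x$, and have period $\Lambda=2\pi/k$. The velocity scale $c$ is the wave speed, that is, the mean speed of the fluid along the bottom in the moving frame. The length scale $h$ is chosen so that the flux is $ch$. For the uniform flow, $h$ is the depth.

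Periodic waves bifurcate from the uniform flow at the positive roots of the dispersion relation
\begin{equation}\label{disp}
\alpha+\beta k^2=k\coth k .
\end{equation}
In the terminology of Haragus, Truong and Wahl\'en \cite{HTW}, Region~I is the set $0<\alpha<1$, where there is one root. Region~II is the open part of $\alpha>1$ where there are two roots $k_{*,1}<k_{*,2}$. The local families extend to global curves of waves; see \cite{WW} and the references there.

We ask two questions about these waves. The first is whether they are \emph{transversely linearly unstable}, in the sense that the linearization of \eqref{euler} has a solution $e^{\sigma t}\cos(\ell z)U(x,y)$ with $\sigma,\ell>0$ and $U\ne0$ periodic in $x$. The second is whether they undergo a \emph{dimension-breaking bifurcation} to steady waves that are periodic in both $x$ and $z$.

For small amplitudes, both questions were answered affirmatively by Haragus \cite{H} for strong surface tension. In \cite{HTW} this was extended to Region~I, to the family at $k_{*,2}$, and to the family at $k_{*,1}$ when $k_{*,2}<2k_{*,1}$. Small solitary waves are treated in \cite{GHS,GHS02,RT11,GSW}, and the three-dimensional instability of small waves without surface tension in \cite{CNS,JRSY,BMR}. Two-dimensional perturbations do not decide the matter, since some small gravity--capillary waves are spectrally stable in two dimensions \cite{SW}.

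At finite amplitude, three-dimensional instabilities and bifurcations were computed by Chen and Saffman \cite{CS} and by Zhang and Melville \cite{ZM}; see \cite{SR} for recent two-dimensional computations. We know of no proof of either phenomenon for gravity--capillary waves beyond small amplitude. The global families of doubly periodic waves in \cite{HToW} issue from flat flows, not from two-dimensional waves.

Our main result follows the waves along the whole of the global curves. We write $q$ for the fluid speed on the surface. The curves are constructed in conformal variables, where the surface may intersect itself. The physical waves, for which it does not, are called \emph{embedded}.

\begin{thm}[Weak surface tension]\label{main}
For almost every pair $(\alpha,\beta)$ of positive numbers with
\begin{equation}\label{region}
\beta\le\tfrac13,\qquad \alpha\beta\le\tfrac16,
\end{equation}
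and for each positive root $k_*$ of \eqref{disp}, the following statements hold.
\begin{enumerate}[(i)]
\item (Existence) A continuous, locally analytic curve of two-dimensional periodic waves with these values of $\alpha,\beta$, parametrized by $r\in\R$, bifurcates from the uniform flow at $r=0$, $k=k_*$. Either it is a closed loop, or $|\log k|+\|\log q\|_\infty\to\infty$ as $|r|\to\infty$.
\end{enumerate}
There is a set $E\subset\R$ without accumulation points such that, for each embedded wave with $r\notin E$, there exists $\ell_*>0$ with the following properties.
\begin{enumerate}[(i)]\setcounter{enumi}{1}
\item (Transverse instability) For every $\ell<\ell_*$ close to $\ell_*$, the linearized equations have a smooth solution $e^{\sigma t}\cos(\ell z)U(x,y)$ with $\sigma>0$ and $U\neq0$ of period $2\Lambda$ in $x$.
\item (Dimension-breaking bifurcation) An analytic family of three-dimensional steady waves, parametrized by small $\delta$, bifurcates from the wave. They have period $2\Lambda$ in $x$ and wavenumber $\ell_*+O(\delta^2)$ in $z$.
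\end{enumerate}
\end{thm}

The second condition in \eqref{region} says that $c$ is at least $(3/2)^{1/4}\approx1.11$ times the minimal phase speed on deep water. The set \eqref{region} meets both Region~I and Region~II, and the theorem applies to all three families, including the one at $k_{*,1}$ with $k_{*,2}>2k_{*,1}$. Theorem~\ref{general} gives a version for all $\alpha,\beta$, for curves of fixed wavelength, and for perturbations of period $\Lambda$. When the surface is a graph, the unstable manifold theorem of Shatah and Zeng \cite[Theorem~4.2]{SZ} turns the growing mode in (ii) into nonlinear instability. We do not use their result here.

The transverse wavenumber enters the linearized steady equations only through $\ell^2$, and $-\ell^2$ is an eigenvalue of a semibounded self-adjoint operator with compact resolvent. If the lowest eigenvalue is negative and simple, then (ii) and, under a nondegeneracy condition, (iii) follow. This mechanism is that of \cite{GHS,RT10,HTW}. Negativity alone is not enough, because the uniform flow has negative double eigenvalues and is stable. The work is to establish both properties when no formula for the wave is available.

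For negativity, we bound the nonlocal part of the energy by a local expression. Bernoulli's law then removes the curvature, and an explicit test function gives the sign for \emph{every} non-flat embedded wave satisfying \eqref{region}. For simplicity, we follow the eigenvalues analytically along the curve, as is done for families of domains in \cite{HJ}. The lowest eigenvalue at large amplitude may be the continuation of any eigenvalue of the uniform flow. We must therefore show that all of its infinitely many double eigenvalues split, at arbitrarily high orders in the amplitude. We continue the splitting coefficients to small \emph{negative} values of $\beta$, where one term dominates, as in the computation of the gaps of Mathieu's equation \cite{LK}. A different limit is used for a related purpose in \cite{BCMV}.

Section~\ref{prelim} describes the two-dimensional waves. The two spectral results are proved in Section~\ref{linear} and applied in Section~\ref{dynamics}. Section~\ref{gen} contains the result for general parameters and completes the proof of Theorem~\ref{main}. Appendix~\ref{appA} states the global bifurcation theorem, and Appendix~\ref{appB} treats the splitting coefficients.

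\section{Preliminaries}\label{prelim}

\subsection{Conformal formulation}

We use the complex potential $w=u+\ii v$ as the independent variable, so that $\varphi=u$ and the fluid corresponds to the strip $0<v<1$. Means over a period in $u$ are written $\langle\cdot\rangle$. Fix $\gamma\in(0,1)$. An odd function $\theta=\sum_{j\ge1}\theta_j\sin(jku)$ of class $C^{2,\gamma}$ on $v=1$ determines a holomorphic function $\tau+\ii\theta$ on the strip by
\begin{equation}\label{ext}
\theta=\sum_{j\ge1}\theta_j\frac{\sinh(jkv)}{\sinh(jk)}\sin(jku),\qquad
\tau=\bar\tau-\sum_{j\ge1}\theta_j\frac{\cosh(jkv)}{\sinh(jk)}\cos(jku),
\end{equation}
where the constant $\bar\tau$ is fixed by $\langle e^{\tau}\rangle_{v=0}=1$. The map $x+\ii y=Z(w)=\int_0^we^{\tau+\ii\theta}\dd w$ sends $v=0$ to the bottom and satisfies $Z(w+\Lambda)=Z(w)+\Lambda$. Cauchy's theorem gives
\begin{equation}\label{cauchy}
\langle e^{\pm\tau}\cos\theta\rangle_{v=1}=\langle e^{\pm\tau}\rangle_{v=0}.
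\end{equation}

On $v=1$, the function $\theta$ is the inclination of the surface, $q=e^{-\tau}$ is the speed, $\dd s=\dd u/q$ is the arclength, and $\kappa=\theta_s$ is the curvature. The steady equations reduce to Bernoulli's law
\begin{equation}\label{bern}
\tfrac12q^2+\alpha y-\beta\kappa=B\quad\text{on }v=1 .
\end{equation}
Its derivative is $\beta\theta_{ss}=\alpha\sin\theta+qq_s$, or equivalently
\begin{equation}\label{theta}
\beta(\theta_{uu}-\tau_u\theta_u)=\alpha e^{2\tau}\sin\theta-e^{-\tau}\tau_u .
\end{equation}
A \emph{wave} is a solution $(\alpha,\beta,k,\theta)$ of \eqref{theta} with $\alpha,\beta,k>0$. It is \emph{flat} if $\theta=0$, and \emph{embedded} if $Z$ is injective on the closed strip. Waves are smooth, by bootstrapping in \eqref{theta}. To compare different periods we regard $\theta$ as a function of $ku$.

A \emph{bifurcation curve from $(k_0,\beta_0)$} is a continuous family of waves, parametrized by $r$ in an open interval containing $0$, with three properties:
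\begin{itemize}
\item near each $r$ it becomes analytic, with values in $\R^3\times C^{2,\gamma}$, after a homeomorphic change of parameter;
\item the wave at $r=0$ is flat, has $(k,\beta)=(k_0,\beta_0)$, and satisfies \eqref{disp};
\item the waves with small $r\ne0$ are not flat.
\end{itemize}
All of $\alpha,\beta,k$ may vary along the curve.

\subsection{Two-dimensional steady periodic waves}

The linearization of \eqref{theta} at $\theta=0$ multiplies $\sin(jku)$ by $jk\coth(jk)-\alpha-\beta j^2k^2$. Set
\[
\alpha_0=\alpha_0(k,\beta)=k\coth k-\beta k^2 ,
\]
and suppose that for $\alpha=\alpha_0$ this multiplier is nonzero for all $j\ge2$. We apply the Crandall--Rabinowitz theorem \cite{CR} with $\alpha$ as bifurcation parameter. The nearby non-flat waves are exactly the members with $\eps=\theta_1\ne0$ of a family
\begin{equation}\label{stokes}
\theta=\eps\sin(ku)+O(\eps^2),\qquad \alpha=\alpha_0+O(\eps^2),
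\end{equation}
which is analytic in $(k,\beta,\eps)$. Changing the sign of $\eps$ translates the wave by $\Lambda/2$.

The Taylor coefficients in $\eps$ are found recursively from \eqref{theta}. The only divisions that involve $\beta$ are by the numbers $\alpha_0+\beta j^2k^2-jk\coth(jk)$ with $j\ge2$. These are affine in $\beta$, and they are nonzero at $\beta=0$ because $k\coth k$ is increasing. Induction therefore gives two properties.
\begin{enumerate}[(P1)]
\item The coefficients of $\eps^p$ in $\theta$ and $\tau$ contain only harmonics $e^{\ii jku}$ with $|j|\le p$.
\item For fixed $k$, the Taylor coefficients of $\theta$, $\tau$ and $\alpha$ are rational functions of $\beta$ without a pole at $\beta=0$.
\end{enumerate}

\begin{prop}\label{exist}
Fix $\alpha,\beta>0$. If $k_*$ is a simple root of \eqref{disp} and none of $2k_*,3k_*,\dots$ is a root, then there is a bifurcation curve from $(k_*,\beta)$ as in Theorem~\ref{main}(i).
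\end{prop}

\begin{proof}
Inverting $\partial_u^2$ on odd functions writes \eqref{theta} as $\theta=K(\log k,\theta)$. The map $K$ is analytic, and it sends bounded subsets of $\R\times C^{2,\gamma}$ to bounded subsets of $C^{3,\gamma}$. This gives the Fredholm and compactness hypotheses of Theorem~\ref{global}. The kernel at $k_*$ is spanned by $\sin(ku)$, and transversality is the simplicity of the root. Hence the curve is a loop, or $|\log k|+\|\theta\|_{C^{2,\gamma}}\to\infty$.

A bound on $|\log k|+\|\log q\|_\infty$ bounds $y$. It also bounds $B$, as one sees by integrating \eqref{bern} and using $\int\kappa\dd s=0$. Then \eqref{bern} bounds $\theta_u$. The map $\theta\mapsto\tau-\bar\tau$ is bounded in H\"older spaces, so two more uses of \eqref{bern} bound $\theta$ in $C^{2,\gamma}$.
\end{proof}

\section{Analysis of the linear operator}\label{linear}

\subsection{The linear operator $\A_N$}

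We displace the surface by $\zeta$ along its outward normal and add $\phi$ to the potential. On the unperturbed surface, $\partial_n(\frac12|\nabla\varphi|^2)=q^2\kappa$ and $\varphi_{nn}=-q_s$. The variation of $\mathcal K$ is $\zeta_{ss}+\zeta_{zz}+\kappa^2\zeta$. For perturbations proportional to $e^{\sigma t}\cos(\ell z)$, the linearization of \eqref{euler} is therefore
\begin{equation}\label{lin}
\begin{aligned}
&\phi_{xx}+\phi_{yy}=\ell^2\phi\quad\text{in the fluid},\qquad \phi_y=0\quad\text{on the bottom},\\
&\partial_n\phi=\sigma\zeta+(q\zeta)_s,\qquad
\sigma\phi+q\phi_s-\beta\zeta_{ss}+(V+\beta\ell^2)\zeta=0\quad\text{on the surface},
\end{aligned}
\end{equation}
where
\[
V=\alpha\cos\theta+q^2\kappa-\beta\kappa^2 .
\]

Let $N\in\{1,2\}$ and $\mathbb T_N=\R/N\Lambda\Z$. For $U=(\zeta,\phi)$ in $\mathcal V=H^1(\mathbb T_N)\times H^1(\mathbb T_N\times(0,1))$, we define
\begin{align*}
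\fa[U]&=\int\big(\beta|\zeta_s|^2+V|\zeta|^2\big)\dd s-2\operatorname{Re}\int\phi\,\overline{(q\zeta)_u}\dd u+\iint|\nabla\phi|^2\dd u\dd v,\\
\fm[U]&=\beta\int|\zeta|^2\dd s+\iint e^{2\tau}|\phi|^2\dd u\dd v,\qquad
\fj(U,\tilde U)=\int\big(\phi\,\overline{\tilde\zeta}-\zeta\,\overline{\tilde\phi}\big)\dd s .
\end{align*}
Single integrals are over $v=1$. The forms $\fa$ and $\fm$ are Hermitian, $\fj$ is skew-Hermitian, and all three are real. The weak form of \eqref{lin} is
\begin{equation}\label{weak}
(\fa+\sigma\fj+\ell^2\fm)(U,\tilde U)=0\qquad\text{for all }\tilde U\in\mathcal V .
\end{equation}
The form $\fa+\ell^2\fm$ is the energy of the linearized problem. These forms make sense for all waves, embedded or not.

By the trace inequality
\begin{equation}\label{trace}
\|\phi(\cdot,1)\|_{L^2}^2\le\|\phi\|_{L^2}^2+2\|\phi\|_{L^2}\|\phi_v\|_{L^2},
\end{equation}
the middle term of $\fa$ and the form $\fj$ have relative bound zero with respect to the square of the norm of $\mathcal V$. Thus $\fa$ is closed and bounded below in the $L^2$ space with inner product $\fm$. It defines a self-adjoint operator $\A_N$ with compact resolvent, and we denote its lowest eigenvalue by $\mu_N$. The solutions of \eqref{lin} with $\sigma=0$ are the eigenfunctions of $\A_N$ with eigenvalue $-\ell^2$.

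We record four facts.
\begin{itemize}
\item $\A_1$ is the restriction of $\A_2$ to the $\Lambda$-periodic functions.
\item $\A_N$ commutes with the reflection $S(\zeta,\phi)(u)=(\zeta(-u),-\phi(-u))$. We write $\A_N^+$ for its restriction to $\{SU=U\}$.
\item The kernel of $\A_N$ contains $(0,1)$ and $(\sin\theta,e^{-\tau}\cos\theta)$, which come from adding a constant to $\varphi$ and from translation in $x$. They are independent unless the wave is flat. In particular $\mu_N\le0$.
\item Along an analytic one-parameter family of waves, the eigenvalues of $\A_N$, repeated according to multiplicity, are given by countably many functions that are analytic on the whole parameter interval. The same holds for $\A_N^+$.
\end{itemize}
For the last fact, rescale $u$ to fix the period, and multiply $\zeta$ and $\phi$ by the square roots of the weights in $\fm$. The Hilbert space and the form domain are then independent of the parameter. We obtain a self-adjoint holomorphic family of type (B) with compact resolvent, to which \cite[Chapter~VII, Theorem~3.9 and Remark~4.22]{Kato} applies.

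\subsection{Spectral properties at small amplitude}

Let $\theta=0$ and $\alpha=\alpha_0$. The operator $\A_2$ decomposes along the modes $e^{\ii jku}$ with $j\in\frac12\Z$. Put $\nu_j^2=j^2k^2-\lambda$ and
\begin{equation}\label{dj}
d_j(\lambda)=\alpha_0+\beta\nu_j^2-j^2k^2\frac{\coth\nu_j}{\nu_j},\qquad
b_j(\lambda)=\frac{j^2k^2\nu_j^{-1}\coth\nu_j-k\coth k}{\nu_j^2-k^2}.
\end{equation}
Both functions are meromorphic in $\lambda$, and $d_j=(\nu_j^2-k^2)(\beta-b_j)$.

For $j\ne0$, the eigenvalues in mode $j$ are the zeros of $d_j$. Each has one eigenfunction in that mode, with $\phi$ proportional to $\cosh(\nu_jv)$. Mode $0$ contributes the zero $\alpha_0/\beta$ of $d_0$ and the numbers $m^2\pi^2$ with $m=0,1,2,\dots$. We denote by
\[
\mathcal Z=\{j^2k^2+m^2\pi^2:\ j\in\tfrac12\Z,\ m\in\Z\}
\]
the spectrum of the Neumann Laplacian on the strip. Note that $0\in\mathcal Z$.

Now take the waves \eqref{stokes}, with $\lambda\notin\mathcal Z$ and $\eps$ small. Define $\mathcal Gf=\phi(\cdot,1)$, where
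\begin{equation}\label{neumann}
-\phi_{uu}-\phi_{vv}=\lambda e^{2\tau}\phi,\qquad \phi_v(\cdot,0)=0,\qquad \phi_v(\cdot,1)=f .
\end{equation}
Eliminating $\phi$ identifies $\ker(\A_2-\lambda)$ with the kernel of the operator $\T\colon H^2(\mathbb T_2)\to L^2(\mathbb T_2)$ given by
\begin{equation}\label{T}
\T\zeta=-\beta(q\zeta_u)_u+q^{-1}(V-\beta\lambda)\zeta+q\,\partial_u\mathcal G\,\partial_u(q\zeta).
\end{equation}
Write $\T=\sum_p\eps^p\T_p$. The operator $\T_0$ multiplies mode $j$ by $d_j(\lambda)$. By (P1) and the Neumann series for \eqref{neumann}, $\T_p$ changes $j$ only by integers of modulus at most $p$.

For a positive integer $j'-j$, let $t_{j'j}$ be the coefficient of $e^{\ii j'ku}$ in $\T_{j'-j}e^{\ii jku}$. For $n\in\{\frac12,1,\frac32,\dots\}$ we set
\begin{equation}\label{Cn}
C_n(\lambda,\beta)=\sum_{-n=j_0<j_1<\dots<j_p=n}(-1)^{p-1}\,
\frac{t_{j_pj_{p-1}}\cdots t_{j_1j_0}}{d_{j_{p-1}}\cdots d_{j_1}} ,
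\end{equation}
where the sum runs over all increasing chains with integer steps.

We call a pair $(k,\beta)$ with $\alpha_0>0$ \emph{admissible} if the following two conditions hold.
\begin{enumerate}[({A}1)]
\item The pair $(\alpha_0,\beta)$ lies in Region~I or~II, and no two distinct positive roots of \eqref{disp} have an integer ratio.
\item Let $n\in\frac12\Z$ with $n\ge0$, and let $\lambda$ be a real zero of $d_n$ with $(n,\lambda)\neq(1,0)$. Then $\lambda\notin\mathcal Z$, $d_j(\lambda)\ne0$ for $|j|\ne n$, and $C_n(\lambda,\beta)\ne0$ if $n>0$.
\end{enumerate}

\begin{lem}\label{adm}
For each $k>0$, the pair $(k,\beta)$ is admissible for all but countably many $\beta\in(0,k^{-1}\coth k)$. For almost every $(\alpha,\beta)$, the pair $(k_*,\beta)$ is admissible for every positive root $k_*$ of \eqref{disp}.
\end{lem}

\begin{proof}
Fix $k$. Condition (A1) fails only if $\alpha_0=1$, or $k$ is a double root, or $mk$ or $k/m$ is a root for some integer $m\ge2$. Each of these determines $\beta$.

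A zero of $d_n$ as in (A2) satisfies $\beta=b_n(\lambda)$. Indeed, $d_n=(1-n^2)k\coth k$ when $\nu_n^2=k^2$. As $\ell\to\infty$,
\begin{equation}\label{bas}
b_n(-\ell^2)=-k\coth k\,\ell^{-2}+n^2k^2\ell^{-3}+O(\ell^{-4}),
\end{equation}
so the functions $b_n$ with $n\geq0$ are nonconstant and pairwise distinct. By Proposition~\ref{nonzero}, the function $\lambda\mapsto C_n(\lambda,b_n(\lambda))$ is meromorphic and not identically zero. If (A2) fails, then $\beta=b_n(\lambda)$ for some $n$ and some $\lambda$ which lies in $\mathcal Z$, or is a zero of $b_n-b_j$ with $|j|\ne n$, or is a zero of $C_n(\cdot,b_n(\cdot))$. There are only countably many such $\lambda$.

Each way in which admissibility can fail is described by the vanishing of continuous functions on an open set of triples $(k,\beta,\lambda)$. The non-admissible pairs therefore form a $\sigma$-compact set, which has measure zero by Fubini's theorem. Its image under the smooth map $(k,\beta)\mapsto(\alpha_0,\beta)$ has measure zero as well.
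\end{proof}

\begin{lem}\label{small}
Let $(k_0,\beta_0)$ be admissible, and let $\lambda_0$ be an eigenvalue of $\A_2$ at the corresponding flat wave. For all non-flat waves sufficiently close to it, the following holds.
\begin{enumerate}[(i)]
\item If $\lambda_0\ne0$, the eigenvalues of $\A_2$ near $\lambda_0$ are simple.
\item If $\lambda_0=0$, there are three eigenvalues of $\A_2$ near $0$, counted with multiplicity, and two of them vanish. Moreover, $0$ is not an eigenvalue of $\A_2^+$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By (A2), either $\lambda_0$ is simple, in which case there is nothing to prove, or $\lambda_0\notin\mathcal Z$ and its eigenspace comes from exactly two modes $\pm n$. Let $\Pi$ be the Fourier projection onto these modes, and let $\Pi'=I-\Pi$. For $(k,\beta,\lambda,\eps)$ near $(k_0,\beta_0,\lambda_0,0)$, the operator $\Pi'\T\Pi'$ is invertible on the range of $\Pi'$. Hence $\ker\T$ is isomorphic to the kernel of the $2\times2$ matrix
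\[
\Pi\T\Pi-\Pi\T\Pi'(\Pi'\T\Pi')^{-1}\Pi'\T\Pi .
\]
Expand the inverse in a Neumann series and consider the entry which maps mode $-n$ to mode $n$. Each factor $\eps^p\T_p$ raises the mode by at most $p$. The entry is therefore $O(\eps^{2n})$, and only the terms in which every factor raises the mode by exactly $p$ contribute at this order. So the entry equals $\eps^{2n}(C_n(\lambda,\beta)+O(\eps))$. By (A2) it is nonzero for $\eps\ne0$, and the kernel has dimension at most one.

(ii) Since $0\in\mathcal Z$, condition (A2) shows that the kernel at the flat wave is spanned by $(0,1)$ and the modes $\pm1$. Two kernel elements persist, as noted above.

The operator $\A_2^+$ has exactly one eigenvalue near $0$. It is analytic in $(k,\beta,\eps)$, even in $\eps$, and zero at $\eps=0$, so it equals $\eps^2(m(k,\beta)+O(\eps^2))$. This eigenvalue is the square of the two small spatial eigenvalues in the symmetric class which are computed in \cite[proof of Theorem~3.1 and Proposition~D.1]{HTW}. It is shown there that, under (A1), this square is asymptotic to a nonzero multiple of the square of the amplitude. After a rescaling, the waves of \cite{HTW} form a curve in the family \eqref{stokes}. Hence $m(k_0,\beta_0)\ne0$.
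\end{proof}

\subsection{Main results}

\begin{thm}[Simplicity]\label{simple}
Consider a bifurcation curve from an admissible pair. There is a set $E$ of parameter values, without accumulation points in the parameter interval, such that for $r\notin E$ the wave is not flat, every negative eigenvalue of $\A_2$ is simple, and $0$ is not an eigenvalue of $\A_2^+$.
\end{thm}

\begin{thm}[Negativity]\label{neg}
For an embedded wave, the following holds.
\begin{enumerate}[(i)]
\item If $4\alpha\beta+\beta^2k^2/N^2<1$, then $\mu_N<0$.
\item If the wave is not flat and \eqref{region} holds, then $\mu_2<0$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{simple}]
Call an open interval a \emph{chart} if the curve is analytic on it after a change of parameter. On a chart, the eigenvalues of $\A_2$ are analytic functions $\lambda_1,\lambda_2,\dots$ of the new parameter. Call $r$ \emph{degenerate} if $\A_2$ has a multiple nonzero eigenvalue. There are two cases.
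\begin{enumerate}[(a)]
\item There are $i\ne j$ with $\lambda_i\equiv\lambda_j\not\equiv0$. Then all but countably many points of the chart are degenerate.
\item There is no such pair. Then only countably many points of the chart are degenerate.
\end{enumerate}
Two overlapping charts share an interval, so they belong to the same case. By connectedness, all charts belong to the same case.

Suppose that this is case (a), and take a chart containing $r=0$. If $\lambda_i(0)\neq0$, then $\lambda_i=\lambda_j$ contradicts Lemma~\ref{small}(i) for small $r\ne0$. If $\lambda_i(0)=0$, then by Lemma~\ref{small}(ii) at most one eigenvalue near $0$ is nonzero. Thus $\lambda_i=\lambda_j=0$ for small $r$, which is again a contradiction. So all charts belong to case (b).

Fix $r_0$ and a positive number which is not an eigenvalue at $r_0$. Near $r_0$, the number of eigenvalues below this level is finite and constant, so they are given by finitely many of the $\lambda_i$. Two of these either vanish identically or agree only at isolated points. Hence the values of $r$ with a multiple negative eigenvalue do not accumulate at $r_0$.

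The other two conditions are handled in the same way. On a chart, $0$ is an eigenvalue of $\A_2^+$ either everywhere or on a set without accumulation points. The first possibility passes to overlapping charts, and Lemma~\ref{small}(ii) excludes it near $r=0$. Likewise, the wave is flat either on a whole chart or on a set without accumulation points, and it is not flat for small $r\neq0$.
\end{proof}

\subsection{Sign of the lowest eigenvalue}

We now prove Theorem~\ref{neg}. Unless stated otherwise, integrals are over one period of the surface, and $L$ is the length of that period. Using \eqref{bern} and $\int\kappa\dd s=0$, we introduce
\begin{equation}\label{PT}
P=B-\alpha y=\tfrac12q^2-\beta\kappa,\qquad
\Theta=\frac1{2\beta}\int q^2\dd s=\frac1\beta\int P\dd s .
\end{equation}

\paragraph{Two inequalities for $P$.}
At a highest point of the surface, Hopf's lemma for the harmonic function $y$ gives $\cos\theta=1$, and so $\kappa=y_{ss}\le0$. Thus $P>0$ at the point where $P$ is smallest, and hence everywhere.

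Since $\kappa\dd x=\mathrm d(\sin\theta)$, the identity \eqref{cauchy} and the Cauchy--Schwarz inequality give
\[
\int P\dd x=\frac12\int q\cos\theta\dd u=\frac\Lambda2\langle e^{-\tau}\rangle_{v=0}\ge\frac\Lambda2 .
\]
Next, let $l(y)$ be the length of the part of the line at height $y$ that lies in one period of the fluid. The wave is embedded, so $0\le l\le\Lambda$. The mean height $y_0=\Lambda^{-1}\int y\dd x$ is positive, and Green's formula yields
\[
\int(y-y_0)^2\dd x=2\int_0^{y_0}(y_0-y)(\Lambda-l(y))\dd y+2\int_{y_0}^\infty(y-y_0)\,l(y)\dd y\ge0 .
\]
As $P$ is affine in $y$, it follows that $\int P^2\dd x\ge\Lambda^{-1}(\int P\dd x)^2$, even if the wave overhangs. Because $\dd s\ge\dd x$ and $P>0$, we conclude that
\begin{equation}\label{two}
\int P^2\dd s\ge\frac\Lambda4,\qquad \Theta\ge\frac{\Lambda}{2\beta}=\frac{\pi}{\beta k}.
\end{equation}

\paragraph{The test function.}
Given $\zeta$ on $\mathbb T_N$, write $\chi=q\zeta=\sum_j\chi_je^{\ii jku}$ with $j\in N^{-1}\Z$. Let $\phi$ be harmonic, with $\phi_v=0$ on $v=0$ and $\phi_v=\chi_u$ on $v=1$. The last two terms of $\fa[(\zeta,\phi)]$ then add up to
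\[
-N\Lambda\sum_{j\ne0}jk\coth(jk)|\chi_j|^2\ \le\ -N\Lambda\sum_jjk|\chi_j|^2=-\int_{\mathbb T_N}\operatorname{Im}(\bar\chi\chi_u)\dd u .
\]
Take $\zeta=e^{\ii\vartheta}$, where $\vartheta$ is real and increases by a multiple of $2\pi/N$ over one period. Completing two squares and using \eqref{PT}, we obtain
\begin{align*}
N^{-1}\fa[(\zeta,\phi)]&\le\int\big(\beta\vartheta_s^2-q^2\vartheta_s+\alpha\cos\theta+q^2\kappa-\beta\kappa^2\big)\dd s\\
&=\beta\int\Big(\vartheta_s-\frac{q^2}{2\beta}\Big)^2\dd s+\alpha\Lambda-\frac1\beta\int P^2\dd s .
\end{align*}
Let $\omega$ be the distance from $\Theta$ to $(2\pi/N)\Z$. With the appropriate sign, $\vartheta_s=q^2/(2\beta)\pm\omega/L$ is an allowed choice. The first term then equals $\beta\omega^2/L$. By the Cauchy--Schwarz inequality, $\beta^2\Theta^2\le L\int P^2\dd s$. Together with \eqref{two}, this gives for $\omega\le\Theta$
\[
N^{-1}\fa[(\zeta,\phi)]\le\alpha\Lambda-\Big(1-\frac{\omega^2}{\Theta^2}\Big)\frac1\beta\int P^2\dd s
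\le\frac{\Lambda}{4\beta}\Big(4\alpha\beta+\frac{\omega^2}{\Theta^2}-1\Big).
\]
Consequently,
\begin{equation}\label{crit}
4\alpha\beta+\frac{\omega^2}{\Theta^2}<1\quad\Longrightarrow\quad\mu_N<0 .
\end{equation}
Since $\omega\le\pi/N$, the second inequality in \eqref{two} gives $\omega/\Theta\le\beta k/N$. This proves Theorem~\ref{neg}(i).

\paragraph{A lower bound for $\Theta$.}
We claim that $\Theta>1.998$ for every non-flat embedded wave with $\beta\le1/3$. We may assume that $\Theta\le2$. Then $k\ge3\pi/2$ by \eqref{two}.

Measure $s$ from $u=0$. On $I=(0,L/2)$ we have $\int_I|\theta_s|\dd s\le\beta^{-1}\int_I(\frac12q^2+P)\dd s=\Theta$, and $\theta$ vanishes at both ends of $I$. Therefore $M=\max|\theta|$ satisfies $0<M\le1$.

Set $q_0^2=L^{-1}\int q^2\dd s=2\beta\Theta/L$. The derivative of Bernoulli's law reads
\[
-\beta\theta_{ss}+a(s)\theta=-\tfrac12(q^2-q_0^2)_s,\qquad a=\alpha\frac{\sin\theta}{\theta}\ge0 .
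\]
Let $G(s,s')$ be the Dirichlet Green's function of $-\beta\partial_s^2+a$ on $I$. Then
\[
\theta(s)=\frac12\int_I\partial_{s'}G(s,s')\,\big(q(s')^2-q_0^2\big)\dd s' .
\]
As a function of $s'$, $G$ is nonnegative, convex on each side of $s$, and zero at the ends of $I$. Its derivative jumps by $-1/\beta$ at $s$. All values of $\partial_{s'}G$ thus lie in an interval of length $1/\beta$. Since $q^2-q_0^2$ has mean zero on $I$, we may subtract the midpoint of that interval. Using the evenness of $q$, and then the Cauchy--Schwarz inequality with $\int q\dd s=\Lambda$, we find
\begin{equation}\label{M}
M\le\frac1{8\beta}\int|q-q_0|\,(q+q_0)\dd s
\le\frac{q_0^2L}{4\beta}\Big(1-\frac{\Lambda^2}{q_0^2L^2}\Big)^{1/2}
=\frac\Theta2\Big(1-\frac1{\langle q\rangle\langle q^{-1}\rangle}\Big)^{1/2}.
\end{equation}

We bound the right-hand side as in Zygmund's inequality for conjugate functions. From \eqref{ext} and $\sum\theta_j^2\le2M^2$, we get $|\tau-\bar\tau|\le KM$ on $v=0$, where
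\[
K^2=2\sum_{j\ge1}\frac1{\sinh^2(jk)}\le\frac{\pi^2}{3\sinh^2k}<0.0011 ,
\]
because $\sinh(3\pi/2)>55$. The function $\tau-\bar\tau$ has mean zero, so convexity gives $\langle e^{\pm(\tau-\bar\tau)}\rangle_{v=0}\le\cosh(KM)$. By \eqref{cauchy}, $\langle q\rangle\langle q^{-1}\rangle\cos^2M\le\cosh^2(KM)$. Hence
\[
1-\frac1{\langle q\rangle\langle q^{-1}\rangle}\le\sin^2M+\tanh^2(KM)\le(1+K^2)M^2 .
\]
Inserting this in \eqref{M} and dividing by $M$ gives $\Theta\ge2(1+K^2)^{-1/2}>1.998$, as claimed.

Now take $N=2$. If $\Theta\ge\pi$, then $\omega/\Theta\le1/2$. Otherwise $\omega/\Theta\le\pi/1.998-1<0.573$. In both cases $\omega^2/\Theta^2<1/3$. Since $4\alpha\beta\le2/3$, the criterion \eqref{crit} proves Theorem~\ref{neg}(ii). \qed

\section{Transverse dynamics}\label{dynamics}

In this section we fix an embedded wave and $N\in\{1,2\}$. When $\mu_N$ is negative and simple, we write $\mu_N=-\ell_*^2$ with $\ell_*>0$. We choose a real eigenfunction $U_*=(\zeta_*,\phi_*)$ with $\fm[U_*]=1$. Note that $\zeta_*\ne0$, because $\fa[(0,\phi)]\ge0$ for every $\phi$.

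\subsection{Transverse linear instability}

\begin{prop}\label{inst}
If $\mu_N=0$, then every nonzero $N\Lambda$-periodic solution of \eqref{lin} with real $\ell\ne0$ has $\operatorname{Re}\sigma=0$. If $\mu_N$ is negative and simple, then for every $\ell<\ell_*$ close to $\ell_*$ the system \eqref{lin} has a nonzero smooth $N\Lambda$-periodic solution with $\sigma>0$.
\end{prop}

\begin{proof}
For the first statement, take $\tilde U=U$ in \eqref{weak}. The number $(\fa+\ell^2\fm)[U]$ is positive and $\fj(U,U)$ is purely imaginary, so $\sigma$ is purely imaginary.

For the second statement, note that the forms $\fa+\sigma\fj$ define a holomorphic family of type (B) in $\sigma$. The simple eigenvalue $\mu_N$ continues to an analytic eigenvalue $\lambda(\sigma)$, with eigenfunction $U_*+\sigma U_1+O(\sigma^2)$. Both can be taken real for real $\sigma$, since the forms are real.

Because $\fj(U_*,U_*)=0$, the terms of order $\sigma$ give $\lambda'(0)=0$ and
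\[
(\fa-\mu_N\fm)(U_1,\cdot)=-\fj(U_*,\cdot).
\]
The terms of order $\sigma^2$, tested with $U_*$, give
\[
\tfrac12\lambda''(0)=\fj(U_1,U_*)=-\fj(U_*,U_1)=(\fa-\mu_N\fm)[U_1]\ge0 .
\]
Equality would make $U_1$ a multiple of $U_*$. Then $\fj(U_*,\cdot)=0$, which forces $\zeta_*=0$. Hence $\lambda''(0)>0$.

For $\ell$ slightly smaller than $\ell_*$, the equation $\lambda(\sigma)=-\ell^2$ therefore has a root $\sigma>0$, of order $(\ell_*-\ell)^{1/2}$. The corresponding eigenfunction solves \eqref{weak}. It is smooth, by elliptic regularity applied alternately to $\phi$ and $\zeta$.
\end{proof}

\subsection{Dimension-breaking bifurcation}

\begin{prop}\label{break}
Suppose that $\mu_N$ is negative and simple, and that $0$ is not an eigenvalue of $\A_N^+$. Then there is an analytic family of steady solutions of \eqref{euler}, parametrized by small $\delta$, with the same $\alpha$, $\beta$ and $B$. They have period $N\Lambda$ in $x$ and wavenumber $\ell_\delta=\ell_*+O(\delta^2)$ in $z$. Their surfaces are obtained from that of the wave by the normal displacement $\delta\zeta_*(s)\cos(\ell_\delta z)+O(\delta^2)$.
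\end{prop}

\begin{proof}
Rescale $z$ so that the transverse period $2\pi/\ell$ becomes $2\pi$. Let $\zeta(s,z)$ be doubly periodic and small in $C^{2,\gamma}$, and displace the surface by $\zeta$ along its normal. In the new domain, let $\varphi$ be harmonic, with zero normal derivative on the boundary and with $\varphi-x$ doubly periodic. It is unique up to a constant. Steady solutions are the zeros of
\[
\mathcal F(\zeta,\ell)=\big(\tfrac12|\nabla\varphi|^2+\alpha y-\beta\mathcal K-B\big)\big|_{\text{surface}} .
\]

Using a cutoff in a tubular neighborhood, extend the displacement to a $C^{2,\gamma}$ diffeomorphism which is affine in $\zeta$. The pulled-back Neumann problem has coefficients that are analytic in $(\zeta,\ell)$. By Schauder theory and the implicit function theorem, $\mathcal F$ is analytic with values in $C^{0,\gamma}$. We have $\mathcal F(0,\ell)=0$ and
\[
\mathcal L_\ell\zeta:=\mathrm D_\zeta\mathcal F(0,\ell)\zeta=-\beta(\zeta_{ss}+\ell^2\zeta_{zz})+V\zeta+q\phi_s ,
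\]
where $\phi$ is the periodic harmonic function with Neumann data $(q\zeta)_s$ on the surface and $0$ on the bottom. The last two terms define a compact operator from $C^{2,\gamma}$ to $C^{0,\gamma}$. So $\mathcal L_\ell$ is Fredholm of index zero. It is also symmetric in $L^2(\mathrm ds\,\mathrm dz)$.

Since $\mu_N$ is simple, $\zeta_*$ is even or odd. Put $z_0=0$ in the first case and $z_0=\pi$ in the second. The map $\mathcal F$ commutes with the reflections in $s$ and $z$ and with translations in $z$. We may therefore restrict it to the functions satisfying
\[
\zeta(s,-z)=\zeta(s,z),\qquad \zeta(-s,z+z_0)=\zeta(s,z).
\]
Let $\sum_{m\ge0}\zeta_m(s)\cos(mz)$ be such a function in the kernel of $\mathcal L_{\ell_*}$. A nonzero $\zeta_m$, together with its potential, is an eigenfunction of $\A_N$ with eigenvalue $-m^2\ell_*^2$. This is impossible for $m\ge2$, because $-\ell_*^2$ is the lowest eigenvalue. It is impossible for $m=0$, because $\zeta_0$ is even and $\A_N^+$ is injective. The kernel is thus spanned by $\zeta_*\cos z$, and the range is its orthogonal complement.

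Finally,
\[
\big(\mathcal L_\ell(\zeta_*\cos z),\,\zeta_*\cos z\big)_{L^2}=\pi\min_\phi\,(\fa+\ell^2\fm)[(\zeta_*,\phi)] .
\]
At $\ell=\ell_*$ the minimizer is $\phi_*$, so the derivative of this expression with respect to $\ell$ is $2\pi\ell_*\ne0$. This is the transversality condition, and the Crandall--Rabinowitz theorem gives the family. The translation $z\mapsto z+\pi$ changes the sign of $\delta$, so $\ell_\delta$ is even in $\delta$.
\end{proof}

\section{General parameters}\label{gen}

The conditions \eqref{region} were used only to determine the sign of $\mu_2$. Without them we have the following result.

\begin{thm}[All parameters]\label{general}
Consider a bifurcation curve from an admissible pair, and let $N\in\{1,2\}$. Outside a set of values of $r$ without accumulation points, each embedded wave on the curve satisfies one of the following alternatives.
\begin{enumerate}[(i)]
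\item (Nonnegative energy) $\mu_N=0$, and there is no growing mode with $\ell\neq0$ and period $N\Lambda$ in $x$.
\item (Instability and dimension-breaking) $\mu_N<0$, and statements (ii) and (iii) of Theorem~\ref{main} hold with period $N\Lambda$ and $\ell_*=\sqrt{-\mu_N}$.
\end{enumerate}
The second alternative holds whenever $4\alpha\beta+\beta^2k^2/N^2<1$. For $N=2$ it also holds whenever \eqref{region} is satisfied.
\end{thm}

\begin{proof}
Take the set $E$ from Theorem~\ref{simple}. Since $\A_1$ is a restriction of $\A_2$, the conclusions of that theorem hold for both values of $N$. Propositions~\ref{inst} and~\ref{break} give the alternatives, and Theorem~\ref{neg} gives the last two statements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{adm}, for almost every $(\alpha,\beta)$ the pair $(k_*,\beta)$ is admissible for each positive root $k_*$. By (A1), Proposition~\ref{exist} applies and gives (i). The parameters $\alpha$ and $\beta$ are constant on the curve, so \eqref{region} holds along all of it. Theorem~\ref{general} with $N=2$ gives (ii) and (iii).
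\end{proof}

\begin{rem}
One may instead fix $k$ and the Bond number $\beta/\alpha$, and use $\log c$ as the parameter in Theorem~\ref{global}. By Lemma~\ref{adm}, Theorem~\ref{general} applies to the resulting global curve for \emph{every} wavelength and all but countably many Bond numbers.
\end{rem}

\begin{rem}
Three questions are left open. We do not decide whether the waves with $r\in E$, or those on curves from non-admissible pairs, are unstable. We do not treat waves that cannot be joined to the uniform flow, although Theorem~\ref{neg} and Section~\ref{dynamics} apply to them. Finally, we do not know whether alternative (i) of Theorem~\ref{general} ever occurs for a non-flat wave outside the range of Theorem~\ref{neg}.
\end{rem}

\appendix

\section{Analytic global bifurcation theorem}\label{appA}

We use the theorem of Dancer and of Buffoni and Toland \cite{BT} in the following form, which is a special case of \cite[Theorem~6]{CSV}.

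\begin{thm}\label{global}
Let $X$ and $Y$ be real Banach spaces, and let $F\colon\R\times X\to Y$ be analytic with $F(p,0)=0$ for all $p$. Assume the following.
\begin{enumerate}[(i)]
\item The derivative $\mathrm D_UF$ is Fredholm of index zero at every zero of $F$.
\item Closed bounded sets of zeros of $F$ are compact.
\item The kernel of $\mathrm D_UF(p_*,0)$ is spanned by one vector $U_*\neq0$, and $\partial_p\mathrm D_UF(p_*,0)U_*$ is not in the range of $\mathrm D_UF(p_*,0)$.
\end{enumerate}
Then there is a continuous curve $(p(r),U(r))$, $r\in\R$, of zeros of $F$, with $p(0)=p_*$ and $U(r)=rU_*+o(r)$ as $r\to0$. It has an analytic reparametrization near each of its points. Either it is periodic in $r$, or $|p(r)|+\|U(r)\|\to\infty$ as $|r|\to\infty$.
\end{thm}

\section{The splitting coefficients $C_n$}\label{appB}

\begin{prop}\label{nonzero}
Fix $k>0$ and $n\in\{\frac12,1,\frac32,\dots\}$. The function $\lambda\mapsto C_n(\lambda,b_n(\lambda))$ is meromorphic on $\mathbb C$. As $\ell\to+\infty$,
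\[
C_n\big(-\ell^2,b_n(-\ell^2)\big)=(-1)^{2n-1}\Big(\frac k2\Big)^{2n}\prod_{j=-n+1}^{n-1}\frac{\ell}{k^2(n^2-j^2)}\;\big(1+o(1)\big).
\]
In particular, it is not identically zero.
\end{prop}

\begin{proof}
Each $t_{j'j}$ is a polynomial in $\beta$ and in finitely many Taylor coefficients of the wave \eqref{stokes}. The coefficients of this polynomial are meromorphic in $\lambda$, because they come from finitely many applications of the resolvent of the flat Neumann problem to fixed Fourier modes. By (P2), the formula \eqref{Cn} thus makes sense for complex $\lambda$ and $\beta$. By \eqref{bas}, $b_n$ is nonconstant and differs from $b_j$ for $|j|<n$. So no denominator vanishes identically when we substitute $\beta=b_n(\lambda)$, and the result is meromorphic.

Now let $\lambda=-\ell^2$ and $\beta=b_n(-\ell^2)$, with $\ell\to\infty$. By \eqref{bas},
\begin{equation}\label{lim}
\beta=O(\ell^{-2}),\qquad \alpha_0+\beta\ell^2\to0 .
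\end{equation}
These values of $\beta$ are negative. No wave with such $\beta$ is needed, since only the Taylor coefficients of order at most $2n$ enter \eqref{Cn}. They stay bounded by (P2). We may therefore replace $\tau$, $\theta$ and $\alpha$ by their Taylor polynomials of degree $2n$ in $\eps$.

\paragraph{Denominators.} Since $d_n(\lambda)=0$ and $\nu_j=\ell+O(\ell^{-1})$, we have for $|j|<n$
\[
d_j=d_j-d_n=\frac{k^2(n^2-j^2)}{\ell}+O(\ell^{-2}).
\]

\paragraph{Numerators.} We consider the three terms of \eqref{T} in turn. The first contributes $O(\beta)$ to each $t_{j'j}$.

For the third, let $\eps$ range over a complex disc, independent of $\ell$, on which $\operatorname{Re}e^{2\tau}\ge1/2$. Testing \eqref{neumann} with $\bar\phi$ gives
\[
\|\nabla\phi\|_{L^2}^2+\tfrac12\ell^2\|\phi\|_{L^2}^2\le\|f\|_{L^2}\|\phi(\cdot,1)\|_{L^2}.
\]
With \eqref{trace}, this shows that $\|\mathcal G\|_{L^2\to L^2}=O(\ell^{-1})$ uniformly on the disc. By Cauchy's estimates, the third term contributes $O(\ell^{-1})$ to each $t_{j'j}$.

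The second term is multiplication by $q^{-1}(V+\beta\ell^2)$. Its Taylor coefficients are bounded, by \eqref{lim}. From \eqref{ext} and \eqref{stokes}, its coefficient of $\eps$ is
\[
\big(k-(\alpha_0+\beta\ell^2)\coth k\big)\cos(ku),
\]
which tends to $k\cos(ku)$. Altogether, every $t_{j'j}$ in \eqref{Cn} is bounded, and $t_{j+1,j}\to k/2$.

\paragraph{Conclusion.} A chain with $p$ steps has $p-1$ denominators, so it contributes $O(\ell^{p-1})$ to \eqref{Cn}. The only chain with $p=2n$ is the one with unit steps, and it gives the stated leading term.
\end{proof}

\end{document}
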